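\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\newcommand{\ZZ}{{\mathbb{Z}}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Th}{\operatorname{Th}}
\newcommand{\cone}{\operatorname{cone}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Qd}{\operatorname{Qd}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\PSU}{\operatorname{PSU}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Smooth free actions on products of two spheres]{Smooth free actions on products of two spheres from fusion-stable representations}
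\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a finite group of rank two. Suppose that for each prime $p$ the fusion system of $G$ has a stable representation whose top Chern class is non-zero on every subgroup $(\ZZ/p)^2$. We show that $G$ acts freely and smoothly on a product of two spheres. By a theorem of Jackson, this applies whenever $G$ does not $p'$-involve $\Qd(p)$ for any odd prime $p$. In this generality only actions on finite complexes were known.
\end{abstract}

\keywords{fusion systems, Chern classes, free actions, products of spheres, surgery}
\subjclass[2020]{57S17, 57S25, 57R67, 20J06}

\maketitle

\section{Introduction}\label{s:intro}

Let $G$ be a finite group. Its \textit{rank} is the largest $r$ such that $G$ contains $(\ZZ/p)^r$ for some prime $p$. Swan \cite{S60} showed that every group of rank one acts freely on a finite complex homotopy equivalent to a sphere. For actions on the sphere itself the answer is different. Milnor \cite{M57} showed that every involution of $G$ must then be central, and Madsen, Thomas and Wall \cite{MTW76} proved that every rank one group with this property acts freely and smoothly on a sphere.

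A group acting freely on a product of two spheres has rank at most two \cite{H59}. Adem and Smith \cite{AS01} and Jackson \cite{J07} proved an analogue of Swan's theorem. Put $\Qd(p)=(\ZZ/p)^2\rtimes\SL_2(p)$, and say that $G$ \textit{$p'$-involves} $\Qd(p)$ if $N_G(K)/K$ contains $\Qd(p)$ for some subgroup $K$ of order prime to $p$. If $G$ has rank two and this happens for no odd prime $p$, then $G$ acts freely on a finite complex homotopy equivalent to a product of two spheres. Thickening that complex gives a smooth free action, but on a product of three spheres. Smooth free actions on two spheres have been constructed for $p$-groups and for groups with suitable linear or smooth actions on a sphere \cite{ADU04,UY12}, and for some further families \cite{HU10}. Our aim is to construct them for all of Jackson's groups. Thus no analogue of Milnor's condition arises for these groups.

The input is a representation at each prime. Let $S$ be a Sylow $p$-subgroup of $G$ and let $\cF=\cF_S(G)$ be its fusion system. A representation of $S$ is \textit{$\cF$-stable} if its character is constant on $\cF$-conjugacy classes. Leary and Semeraro \cite{LS24} showed that the Chern classes of such representations lie in $H^*(\cF;\mathbb F_p)$, and described the variety of the subring which they generate. We call a non-zero $\cF$-stable representation \textit{effective} if its top Chern class restricts non-trivially to every subgroup of $S$ isomorphic to $(\ZZ/p)^2$. Our main result is:

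\begin{thm}\label{t:main1}
Let $G$ be a finite group of rank at most two. Suppose that for each prime dividing $|G|$ the fusion system of $G$ has an effective representation. Then $G$ acts freely and smoothly on $S^n\times S^m$ for some odd integers $m>n$. The action is trivial on homology, and $n$ may be taken arbitrarily large.
\end{thm}

Here $S^n\times S^m$ has its standard smooth structure. Jackson determined when effective representations exist, and so we obtain:

\begin{thm}\label{t:main2}
Let $G$ be a finite group of rank two which does not $p'$-involve $\Qd(p)$ for any odd prime $p$. Then $G$ acts freely and smoothly on a product of two spheres.
\end{thm}

\begin{cor}\label{c:main}
A finite group of rank two acts freely and smoothly on a product of two spheres if:
\begin{itemize}
\item[(1)] it has odd order; or
\item[(2)] its Sylow subgroups of odd order are abelian; or
\item[(3)] it is simple, and is neither $\PSL_3(p)$ for an odd prime $p$ nor $\PSU_3(p)$ for a prime $p\equiv-1\pmod 9$.
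\end{itemize}
\end{cor}

To prove Theorem \ref{t:main1}, we first use the stable representations to build a bundle of manifolds $X\to B$ over a contractible $G$-complex, with fibre $S^n\times S^m$ and with $G$ acting freely on $X$. Each Sylow subgroup preserves a fibre, and a combination of these fibres gives a degree one normal map to $X/G$. We then show that its surgery obstruction vanishes, with no calculation of $L$-groups. One of the two spheres is chosen to be the join of two copies of a smaller sphere, and the smaller sphere is a candidate for a Lagrangian. It can fail to be one only because of elements of $G$ which interchange two sheets of the normal map. If $G$ has a central involution, then halving the first sphere avoids this failure. If it has none, we halve the second sphere. The failure is then confined to the fixed sets of involutions in the first sphere, and Glauberman's $Z^*$-theorem lets us keep these below the middle dimension.

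Several ingredients come from earlier work. Building a free action one sphere at a time is the method of \cite{AS01,UY12}, and our bundles come from a theorem of L\"uck and Oliver \cite{LO01}. The complex $B$ is an integral version of the acyclic complexes in \cite{JMO92}. Assembling a normal map from Sylow subgroups goes back to the space form problem \cite{MTW76}. The usefulness in surgery of doubling a complex representation is familiar from the periodicity theorems of Weinberger and Yan \cite{WY05}.

We close the introduction with two remarks on the scope of the results. First, one cannot ask that $n=m$, since $A_4$ does not act freely on any $S^n\times S^n$ \cite{O79}. Secondly, we prove nothing about groups which $p'$-involve $\Qd(p)$. They have no effective representation at $p$; see \cite{OY18,HY26} for discussion of them.

\section{Effective representations}\label{s:eff}

Representations and vector bundles are complex and unitary unless stated otherwise, but dimensions and ranks are real. Throughout, $G$ is a finite group of rank at most two.

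\subsection{Jackson's theorem}
The top Chern class of a representation of an elementary abelian group is the product of the first Chern classes of its summands. So a non-zero $\cF$-stable representation $V$ of $S$ is effective if and only if $V^E=0$ for every $E\le S$ with $E\cong(\ZZ/p)^2$. In particular, the trivial representation is effective when $S$ has rank one.

\begin{thm}\label{t:jackson}
The fusion system of $G$ at the prime $2$ has an effective representation. So does the fusion system at an odd prime $p$, provided that $G$ does not $p'$-involve $\Qd(p)$.
\end{thm}

\begin{proof}
See \cite[Theorem 47]{J07}.
\end{proof}

\subsection{Fixed points of involutions}
Let $S$ be a Sylow $2$-subgroup of $G$. If $G$ has a central involution $z$, then every four-group in $S$ contains $z$, so $\Ind_{\langle z\rangle}^S(\sgn)$ is effective. In the remaining case we need the following:

\begin{prop}\label{p:gap}
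If $G$ has even order and no central involution, then $S$ has an effective representation $V$ with $\dim V^t\le\frac13\dim V$ for every involution $t\in S$.
\end{prop}

\begin{proof}
If $S$ has rank one, induce the sign representation from its subgroup of order two. If $Z(S)$ contains a four-group $E$, then $E$ contains every involution of $S$, and we induce the sum of the three non-trivial characters of $E$. In both cases the value of the induced character on an element depends only on its order, so the character is stable. The other conditions are immediate.

We may therefore assume that $S$ has rank two and that $Z(S)$ contains a unique involution $z$. Let $t\ne z$ be an involution of $S$ and put $E=\langle z,t\rangle$. All involutions of $C_S(E)$ lie in $E$, so $N_S(C_S(E))$ normalises $E$. This normaliser is larger than $C_S(E)$, because $C_S(E)\neq S$. Hence $t$ and $tz$ are conjugate in $S$. For an effective $V$ it follows that
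\begin{equation}\label{e:dims}
\dim V=\dim V^z+2\dim V^t.
\end{equation}
If $z$ is $G$-conjugate to some such $t$, take any effective $V$, using Theorem \ref{t:jackson}. Then \eqref{e:dims} gives $\dim V^z=\frac13\dim V$, and hence the same value for every involution.

Suppose that $z$ is conjugate to no other element of $S$. By the $Z^*$-theorem \cite{Gl66}, $z$ is central modulo the largest normal subgroup $O$ of odd order. Since $z$ is not central in $G$, it acts non-trivially on $O$. As $O$ is soluble, coprime action shows that $z$ acts non-trivially on the Fitting subgroup of $O$, and so on $O_q(G)$ for some odd prime $q$. By \cite[Theorem 5.3.13]{Go80}, it acts non-trivially on a characteristic subgroup $R$ of $O_q(G)$ of exponent $q$, and hence on $R/\Phi(R)$. A group of exponent $q$ and rank at most two has order at most $q^3$ and is generated by two elements. We obtain a homomorphism $\rho:G\to\GL_2(q)$ with $\rho(z)\neq1$, which is therefore injective on $S$.

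Each four-group in $\GL_2(q)$ is diagonalisable and contains $-1$. Hence $\rho(z)=-1$, and $\det\rho(t)=-1$ for every other involution $t$ of $S$. Regard $\det\rho$ as a complex character of $G$, and put $h=[S:\langle z\rangle]$. The sum $V$ of two copies of $\Ind_{\langle z\rangle}^S(\sgn)$ and $h$ copies of $\det\rho$ is stable. Its character is $3h$ at the identity and $-h$ at every involution. So $V$ is effective and $\dim V^t=\frac13\dim V$ for every involution $t$.
\end{proof}

\section{Sphere bundles over a contractible complex}\label{s:bundles}

From now on $G$ satisfies the hypothesis of Theorem \ref{t:main1}. For each prime $p$ dividing $|G|$ we fix an effective representation $V_p$ of a Sylow $p$-subgroup. We distinguish two cases.
\begin{itemize}
\item[(C)] $G$ has a central involution $z$. We put $Z=\langle z\rangle$ and take $V_2$ to be induced from the sign representation of $Z$.
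\item[(N)] $G$ has no central involution. We put $Z=1$, and if $|G|$ is even we take $V_2$ as in Proposition \ref{p:gap}.
\end{itemize}
After passing to multiples, all the $V_p$ have the same dimension, which is at least $6$ and is as large as we please. Call a subgroup $L\le G$ \textit{small} if $LZ/Z$ has prime power order.

\subsection{The base}

\begin{lem}\label{l:base}
There is a finite-dimensional contractible $G$-CW complex $B$ on which $Z$ acts trivially, such that a subgroup has a fixed point in $B$ if and only if it is small.
\end{lem}

\begin{proof}
Replacing $G$ by $G/Z$, we may assume that $Z=1$. We treat the conjugacy classes of non-trivial $p$-subgroups $P$, for all $p$, in order of decreasing size. For each we attach cells with isotropy $P$ so as to make $B^P$ non-empty and $\ZZ_{(p)}$-acyclic. This does not change the fixed sets already treated.

Put $W=N_G(P)/P$. Attach free $W$-cells until $B^P$ is $k$-dimensional and $(k-1)$-connected for some $k\ge2$, and let $H$ be the free abelian group $H_k(B^P)$. Suppose that a Sylow $p$-subgroup $W_p$ of $W$ is non-trivial. Its singular set in $B^P$ is a union of fixed sets of larger $p$-groups, and intersections of these sets have the same form. So the singular set is $\ZZ_{(p)}$-acyclic. Since $W_p$ acts freely on the remaining cells, $H_{(p)}$ is projective over $\ZZ_{(p)}W_p$. This is also true if $W_p=1$. Hence $H_{(p)}$ is projective over $\ZZ_{(p)}W$. By the Eilenberg swindle, it becomes free when we wedge on infinitely many free orbits of $k$-spheres. Choose a basis lying in $H$ and attach $(k+1)$-cells along it.

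Finally take $P=1$. The same argument, applied at every prime, shows that $H$ is cohomologically trivial. Being free abelian, it is projective over $\ZZ G$. The swindle now allows us to make $B$ contractible by attaching free cells.
\end{proof}

\subsection{Two sphere bundles}
In \cite{LS24}, stable representations are realised by bundles after adding copies of the regular representation. That would make the top Chern class zero, so we take multiples instead.

\begin{thm}\label{t:LO}
Let $U$ be a finite-dimensional $G$-CW complex, and let $\theta$ be a class function on $G$ whose restriction to each isotropy group of $U$ is a character. Then there are an integer $k>0$ and a $G$-vector bundle over $U$ whose fibre at each point $x$ has character $k\theta|_{G_x}$.
\end{thm}

\begin{proof}
This is a special case of \cite[Theorem 2.7]{LO01}.
\end{proof}

By stability, there is a class function on $G$ which restricts to the character of each $V_p$. In case (C) we choose it to satisfy $\theta(gz)=-\theta(g)$. Its restriction to each small subgroup is then a character. Let $\eta$ be a bundle over $B$ given by Theorem \ref{t:LO}, and put
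$$Y=S(\eta\oplus\eta)\ \text{ in case (C)},\qquad Y=S(\eta)\ \text{ in case (N)}.$$
Let $n$ be the dimension of the fibres of $Y\to B$. The isotropy groups of $Y$ have prime power order, since $z$ acts as $-1$ on $\eta$ in case (C). They have rank at most one, since each $V_p$ is effective. Thus each non-trivial isotropy group has a unique subgroup of prime order.

Choose $N>n+1$ divisible by $(p-1)|G|$ for every prime $p$ dividing $|G|$, and define
$$\chi(g)=\begin{cases}N&\text{if }g=1,\\ -N/(p-1)&\text{if $g$ has prime order $p$},\\ 0&\text{otherwise.}\end{cases}$$
On a non-trivial isotropy group of $Y$, this is a multiple of the character induced from the reduced regular representation of the subgroup of prime order. So Theorem \ref{t:LO} gives a bundle $\xi_0$ over $Y$, of rank greater than $n+1$, such that $G$ acts freely on $S(\xi_0)$. Approximating its classifying map to a Grassmannian, we may assume that $\xi_0$ is smooth along the fibres of $Y\to B$.

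Let $\xi$ be the sum of $j$ copies of $\xi_0$. The integer $j$ will be taken sufficiently divisible for Lemmas \ref{l:X} and \ref{l:euler} to hold. We define a free $G$-space $X$, two subspaces $X_1,X_2$, and a bundle $\beta$ as follows.
\begin{itemize}
\item[(C)] $X=S(\xi)$, the subspaces $X_1$ and $X_2$ are the parts of $X$ over $S(\eta\oplus0)$ and $S(0\oplus\eta)$, and $\beta=\eta$.
\item[(N)] $X=S(\xi\oplus\xi)$, $X_1=S(\xi\oplus0)$, $X_2=S(0\oplus\xi)$, and $\beta=\xi$.
\end{itemize}
Let $m$ be the dimension of the fibres of $X\to Y$, let $d=n+m$, and let $\ell$ be the rank of $\beta$. We use the same letter for a bundle and its pullbacks.

\begin{lem}\label{l:X}
If $j$ is sufficiently divisible, then:
\begin{itemize}
\item[(1)] $X\to B$ is a bundle of manifolds diffeomorphic to $S^n\times S^m$, where $m>n$ are odd, and $G$ acts trivially on $H_*(X)$;
\item[(2)] $X$, $X_1$ and $X_2$ are $G$-homotopy equivalent to finite free $G$-complexes;
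\item[(3)] $X/X_1$ is the Thom space of $\beta$ over $X_2$. There is a nowhere zero invariant section $s$ of $\beta$ over $X_2$, and pushing $X_2$ to infinity along $s$ gives a $G$-homotopy equivalence $X_2\to X_1$.
\end{itemize}
\end{lem}

\begin{proof}
By Bott periodicity, a complex bundle of rank greater than $n$ over an odd sphere $S^n$ is trivial. Also $G$ preserves the complex orientations of both spheres. This proves (1).

Each space in (2) is a finite-dimensional free $G$-complex with the homotopy type of a closed manifold, so its quotient is finitely dominated. Each is the sphere bundle of a multiple of $\xi_0$ over a base independent of $j$. The chain complex of $S(j\xi_0)$ has a filtration whose $j$ quotients are, by the Thom isomorphism, even suspensions of the chain complex of $S(\xi_0)$. Its finiteness obstruction is therefore divisible by $j$. Since $\widetilde K_0(\ZZ G)$ is finite, (2) follows.

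The complement of $S(\beta\oplus0)$ in $S(\beta\oplus\beta)$ is the total space of $\beta$ over $S(0\oplus\beta)$. Take $s$ to be the tautological section. The ray through $s(y)$ runs from $(0,y)$ to $(y,0)$. This proves (3) in case (N). In case (C) we also use the homotopy invariance of $\xi$ along these rays.
\end{proof}

\subsection{Twisted Euler classes}\label{ss:euler}
Let $\Gamma\le G$ be a $2$-group and let $\epsilon:\Gamma\to\{\pm1\}$ be a non-trivial homomorphism whose kernel $\Gamma_0$ contains $\Gamma\cap Z$. Fix a point of $B^\Gamma$. In this subsection $Y$ and $X_2$ denote the fibres over that point, which are closed smooth $\Gamma$-manifolds.

Let $\Gamma$ act on $I=[-1,1]$ through $\epsilon$. Then $(x,w)\mapsto w\,s(x)$ is an invariant section of $\beta\otimes\epsilon$ over $X_2\times I$, which does not vanish on $X_2\times\partial I$. It has a relative Euler class in integral Borel cohomology,
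$$\delta\in H^\ell_\Gamma(X_2\times I,X_2\times\partial I).$$
In case (N), let $F\subseteq Y$ be the union of the fixed spheres of the involutions in $\Gamma\setminus\Gamma_0$. An isotropy group has at most one involution. So these spheres are disjoint, and $\Gamma_0$ acts freely on $F$.

\begin{lem}\label{l:euler}
In case \textup{(C)}, $\delta=0$. In case \textup{(N)}, if $j$ is sufficiently divisible then $\delta$ vanishes on the part of $X_2$ over $Y\setminus F$.
\end{lem}

\begin{proof}
Let $\alpha$ be a $\Gamma$-bundle over a space $U$. Glue two copies of $U\times I$ along $U\times\partial I$. Put $\alpha$ on the first copy and $\alpha\otimes\epsilon$ on the second, and identify them over $U\times\{w\}$ by multiplication by $w=\pm1$. Call the resulting bundle $\widehat\alpha$, and define
$$\delta(\alpha)=e(\widehat\alpha)-e(\alpha),$$
where $e$ denotes the Euler class. This class vanishes on the first copy, and so lies in the direct summand $H^*_\Gamma(U\times I,U\times\partial I)$. It is natural in $U$, and
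\begin{equation}\label{e:power}
\delta(j\alpha)=(e(\alpha)+\delta(\alpha))^j-e(\alpha)^j.
\end{equation}
Over $X_2$ the sections $s$ and $ws$ glue to a section of $\widehat\beta$ with no zeros on the first copy, and $e(\beta)=0$. Hence $\delta=\delta(\beta)$.

Suppose that $U$ is an orbit $\Gamma/L$, and that the fibre $W$ of $\alpha$ satisfies $W\otimes\epsilon\cong W$ as a representation of $L$. Then $\widehat\alpha$ is obtained from two copies of $\alpha$ by a gluing function with values in the connected group $\Aut_{L\cap\Gamma_0}(W)$. So $\widehat\alpha\cong\alpha$ and $\delta(\alpha)=0$.

In case (C), $\beta$ is pulled back from a representation of $\Gamma$ whose character vanishes outside $Z$. Since $\epsilon$ is trivial on $\Gamma\cap Z$, the previous paragraph with $L=\Gamma$ gives $\delta=0$.

In case (N), take $U=Y\setminus F$. If $L$ is an isotropy group of $U$, then $\epsilon$ is trivial on the elements of order at most two in $L$, and $\chi$ vanishes on the others. So $\delta(\xi_0)$ vanishes on every orbit in $U$. As $U$ is finite-dimensional, $\delta(\xi_0)$ is nilpotent. It has finite order, because its degree exceeds $n+1$. Expanding \eqref{e:power} now shows that $\delta(\xi)=0$ over $U$ when $j$ is sufficiently divisible.
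\end{proof}

There are finitely many pairs $(\Gamma,\epsilon)$. We now fix $j$ so that Lemma \ref{l:X} holds and Lemma \ref{l:euler} holds for all of them.

\section{The surgery problem}\label{s:surgery}

\subsection{A normal map}
Let $T$ be the tangent bundle along the fibres of $X\to B$. Since $B$ is contractible, fibrewise Atiyah duality \cite{MS06} identifies the Thom spectrum $X^{-T}$ with the dual of $X_+$, compatibly with the action of $G$ and with Atiyah duality on each fibre. Since $X$ is equivalent to a finite free complex, the norm map from homotopy orbits to homotopy fixed points gives an isomorphism
\begin{equation}\label{e:atiyah}
\pi_0\big((X/G)^{-T}\big)\cong\pi^0(X/G)
\end{equation}
between stable homotopy and stable cohomotopy. Thus $X/G$ is an oriented finite Poincar\'e complex of dimension $d$ with Spivak fibration $-T$.

Let $L$ be a small subgroup containing $Z$, and let $X_b$ be the fibre over a point $b\in B^L$. Then $G\times_LX_b$ is a closed free $G$-manifold. Its natural map to $X$ pulls $T$ back to the tangent bundle, and is $G$-homotopy equivalent to the projection $G/L\times X\to X$. Under \eqref{e:atiyah}, its Pontryagin--Thom class corresponds to the transfer of $1$ along $X/L\to X/G$. This transfer is the image of $[G/L]$ under the ring homomorphism from the Burnside ring of $G/Z$ to $\pi^0(X/G)$.

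The indices of these subgroups $L$ have greatest common divisor $1$. So some integer combination $A_0$ of the $[G/L]$ has cardinality $1$, and then $1-A_0$ is nilpotent in $\pi^0(X/G)$. For large $k$, the element
$$A=1-(1-A_0)^k$$
therefore maps to $1\in\pi^0(X/G)$. It is a multiple of $A_0$, so it is again a combination of orbits $G/L$ with $L$ small and containing $Z$.

Write $A=[\Omega_+]-[\Omega_-]$ and $\Omega=\Omega_+\sqcup\Omega_-$. Let $M$ be the disjoint union of the manifolds $G\times_LX_b$, one for each orbit in $\Omega$, with the stable bundle data reversed on the orbits in $\Omega_-$. Let $t:S^0\to\Sigma^\infty(\Omega\sqcup *)$ be the $G/Z$-equivariant transfer, taken with sign $-1$ on $\Omega_-$.

\begin{lem}\label{l:normal}
The map $M/G\to X/G$ is a degree one normal map. Moreover:
\begin{itemize}
\item[(1)] under $M\simeq\Omega\times X$, its stable Umkehr map is $t\wedge\id_X$;
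\item[(2)] forgetting the action, $M\to X$ is normally bordant to the inclusion of a fibre.
\end{itemize}
\end{lem}

\begin{proof}
The Pontryagin--Thom class of $M/G$ corresponds to $1$ under \eqref{e:atiyah}. So the map has degree one, and the duality which it determines on $X$ is fibrewise Atiyah duality. The Umkehr map is the dual of $M^{-T}\to X^{-T}$. On each orbit of $\Omega$ this dual is the transfer, with the appropriate sign, which proves (1). For (2), each component of $M$ is a fibre of $X\to B$, and a path in $B$ gives a normal bordism between two fibres. Counted with signs, there is one component.
\end{proof}

\subsection{The quadratic kernel}
We use Ranicki's description of the surgery obstruction \cite{R80}. Write $C(-)$ for chain complexes and put $\Pi=G\times\Sigma_2$. If $C$ is a finite complex of free $\ZZ G$-modules, then $\Pi$ acts on $C\otimes_\ZZ C$, with $\Sigma_2$ interchanging the factors. A $d$-dimensional quadratic structure on $C$ is an element of the hyperhomology group $H_d(\Pi;C\otimes C)$. Its transfer to $H_d(G;C\otimes C)$ determines a chain map $C^{d-*}\to C$, and the structure is \textit{Poincar\'e} if this map is an equivalence. The group $L^h_d(\ZZ G)$ is the cobordism group of quadratic Poincar\'e complexes. The surgery obstruction of a normal map is the class of its \textit{quadratic kernel}, which is the cone of the Umkehr map, with the structure obtained by applying the quadratic construction to the fundamental class.

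By Lemma \ref{l:normal}(1), our quadratic kernel $(C,\psi)$ has
$$C=\Lambda\otimes C(X),\qquad\Lambda=\ZZ\Omega\Big/\ZZ\Big(\sum_{a\in\Omega_+}a-\sum_{a\in\Omega_-}a\Big).$$
Here $\Lambda$ is free abelian of finite rank, so $C$ is equivalent to a finite free complex.

\begin{defn}
A \textit{symbol} $\tau=(\Gamma,\epsilon,a,a')$ consists of a subgroup $\Gamma\le G$, a homomorphism $\epsilon:\Gamma\to\Sigma_2$, and a point $(a,a')\in\Omega\times\Omega$ fixed by the graph of $\epsilon$. We identify $\Gamma$ with this graph in $\Pi$. The map
$$X\to M\times M,\qquad x\mapsto\big((a,x),(a',x)\big)$$
is then $\Gamma$-equivariant. Let $\psi_\tau\in H_d(\Pi;C\otimes C)$ be the image of the fundamental class $[X/\Gamma]$ under this map, and put
$$\lambda_\tau=\sum_{\gamma\in\Pi/\Gamma}\gamma(a\otimes a')\in(\Lambda\otimes\Lambda)^G.$$
\end{defn}

The transfer of $\psi_\tau$ to $G$ is $\lambda_\tau\otimes\Delta_*[X/G]$, where $\Delta$ is the diagonal of $X$.

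\begin{lem}\label{l:kernel}
There are integers $c_\tau$ such that $\psi=\sum c_\tau\psi_\tau$, where in each symbol $\Gamma$ has prime power order and $\epsilon$ is trivial on $\Gamma\cap Z$. The tensor $\lambda=\sum c_\tau\lambda_\tau$ is unimodular.
\end{lem}

\begin{proof}
The quadratic construction on a stable map $f:X_+\to M_+$ is induced by its geometric Hopf invariant \cite{CR17}. This is the stable $\Pi$-map
$$H(f):X_+\to(E\Sigma_2\times M\times M)_+$$
given by the difference of $(f\wedge f)\Delta$ and $\Delta f$, which agree on $\Sigma_2$-fixed points. The construction is compatible with suspension by representations of $G$. Since $X$ is free, allowing such suspensions gives the same stable maps as allowing only trivial ones. Directly from the definition, $H(t\wedge\id_X)=H(t)\wedge\Delta$, where
$$H(t)\in\pi_0^{(G/Z)\times\Sigma_2}\big((E\Sigma_2\times\Omega\times\Omega)_+\big).$$
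This group is generated by the transfers of orbits on which $\Sigma_2$ acts freely, equipped with maps to $\Omega\times\Omega$. (If $\Omega_-$ is empty, $H(t)$ is the set of ordered pairs of distinct points of $\Omega$.) Such an orbit is given by a symbol $\tau$ with $Z\le\ker\epsilon$, and it contributes $\psi_\tau$.

For each of these symbols, choose Sylow subgroups $\Gamma_p$ of $\Gamma$ and integers $k_p$ with $\sum k_p[\Gamma:\Gamma_p]=1$. Then $[X/\Gamma]$ is the image of $\sum k_p[X/\Gamma_p]$, so we may replace $\Gamma$ by the $\Gamma_p$. Finally, the duality map of $(C,\psi)$ is the tensor product of $\lambda$ with Poincar\'e duality for $X$. It is an equivalence, so $\lambda$ is unimodular.
\end{proof}

\section{Vanishing of the surgery obstruction}\label{s:vanishing}

\subsection{A null-homotopy of the diagonal}
Write $\Th=X/X_1$, the Thom space of $\beta$ over $X_2$. Its diagonal factors $\Pi$-equivariantly as
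\begin{equation}\label{e:diag}
\Th\longrightarrow\Th\big(\beta\oplus(\beta\otimes\sgn)\big)\longrightarrow\Th\wedge\Th,
\end{equation}
where $\sgn$ is the sign representation of $\Sigma_2$, and the two maps are $v\mapsto(v,0)$ and $(v,w)\mapsto(v-w,v+w)$ on fibres. Setting $w=rs$ for $0\le r\le\infty$ gives a $G$-equivariant null-homotopy $h$ of the diagonal. It has two properties.
\begin{itemize}
\item[(a)] Interchanging the factors does not change $h$ up to $G$-homotopy. Indeed, it replaces $s$ by $-s$, and these are joined by the sections $e^{i\theta}s$.
\item[(b)] The chain map $C(X,X_1)^{d-*}\to C(X_1)$ determined by $[X]$ and $h$ is an equivalence. Indeed, $h$ is homotopic to the null-homotopy $(v,v+rs)$, which pushes the second coordinate into $X_1$. So the chain map is the composite of the Thom isomorphism, Poincar\'e duality for $X_2$, and the equivalence $X_2\to X_1$ of Lemma \ref{l:X}(3).
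\end{itemize}

We would like to use $D=\Lambda\otimes C(X,X_1)$ as a null-cobordism of $(C,\psi)$. In case (N) we must first remove some cells. Fix a finite $G$-CW model for $X_2$. In case (N), let $K$ be its skeleton of dimension $(n-3)/2$. By Proposition \ref{p:gap} and since $n\geq5$, each of the sets $F$ in Section \ref{ss:euler} satisfies
\begin{equation}\label{e:gap}
\dim F\le\frac{n+1}3-1\le\frac{n-3}2.
\end{equation}
In case (C), let $K$ be empty. Define
$$D'=\Lambda\otimes\widetilde C\big(\Th(\beta|_K)\big),\qquad\overline D=D/D',\qquad\cE=\overline D\otimes\overline D,$$
and let $\cQ$ be the cone of $C\otimes C\to\cE$. For $\mu\in(\Lambda\otimes\Lambda)^G$, the cycle $\mu\otimes\Delta_*[X/G]$ and the null-homotopy $\mu\otimes h$ define a class
$$\langle\mu\rangle\in H_{d+1}(G;\cQ),$$
which is additive in $\mu$.

\begin{prop}\label{p:lift}
For each symbol $\tau$ in Lemma \ref{l:kernel}, there is a class in $H_{d+1}(\Pi;\cQ)$ whose boundary is $\psi_\tau$ and whose transfer to $G$ is $\langle\lambda_\tau\rangle$.
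\end{prop}

\begin{proof}
Let $\tau=(\Gamma,\epsilon,a,a')$. If $\epsilon$ is trivial, then $h$ is $\Gamma$-equivariant and defines a class with boundary $\psi_\tau$. By (a), its transfer is $\langle\lambda_\tau\rangle$.

Suppose that $\epsilon$ is non-trivial. Then $\Gamma$ is a $2$-group, and we are in the situation of Section \ref{ss:euler}. We may replace $X$, $X_1$ and $X_2$ by their fibres over the chosen point of $B^\Gamma$, since the inclusions are $\Gamma$-homotopy equivalences. The null-homotopy $h$ is $\Gamma_0$-equivariant. It suffices to find a null-homotopy of the image of $[X/\Gamma]$ in the $\Gamma$-homology of $\cE$ whose transfer to $\Gamma_0$ agrees with $h$ up to a boundary. For then the resulting class in $H_{d+1}(\Gamma;\cQ)$ maps to a class with the required properties, because $\Pi=G\Gamma$ and $G\cap\Gamma=\Gamma_0$.

The exact sequence $0\to\ZZ\to\ZZ[\Gamma/\Gamma_0]\to\ZZ^\epsilon\to0$ shows that there is a single obstruction
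$$o\in H_{d+1}(\Gamma;\cE\otimes\ZZ^\epsilon)$$
to finding such a null-homotopy. It is represented by $h$ together with its translate under $\Gamma\setminus\Gamma_0$. These form a $\Gamma$-map from $(X\times I)/(X\times\partial I)$ to the middle space of \eqref{e:diag}, given by the section $ws$ of $\beta\otimes\epsilon$. Under the Thom isomorphism, the image of the fundamental class under this map is the Poincar\'e dual
$$\delta'\in H^\Gamma_{d+1-2\ell}(X_2;\ZZ^\epsilon)$$
of the relative Euler class $\delta$. Thus $o$ is the image of $\delta'$ under the Thom isomorphism and the map induced by the diagonal $X_2\to X_2\times X_2$, tensored with $a\otimes a'$. In case (C), Lemma \ref{l:euler} gives $\delta=0$, and we are done.

In case (N) we have $d+1-2\ell=n$. Let $P$ be the part of $X_2$ over $F$. By Lemma \ref{l:euler} and Poincar\'e--Lefschetz duality, $\delta'$ comes from the homology of $P$, and hence from that of its $n$-skeleton $P^{(n)}$ as a free $\Gamma$-complex. Now $\Gamma_0$ acts freely on $F$, and $P\to F$ is a sphere bundle with fibre of dimension $\ell-1>n$. So it has a $\Gamma_0$-equivariant section, and $P^{(n)}$ deforms $\Gamma_0$-equivariantly into the image of that section. By \eqref{e:gap} and cellular approximation, $P^{(n)}\to X_2$ is therefore $\Gamma_0$-homotopic to a map into $K$.

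The $\Gamma$-space $X_2\times X_2$, on which $\Gamma\setminus\Gamma_0$ also interchanges the factors, is coinduced from the $\Gamma_0$-space $X_2$. It follows that the diagonal $P^{(n)}\to X_2\times X_2$ is $\Gamma$-homotopic to a map into $K\times K$. This homotopy is covered by maps of the bundle $\beta\times\beta$. So $o$ comes from the homology of $D'\otimes D'\otimes\ZZ^\epsilon$, which maps to zero in $\cE\otimes\ZZ^\epsilon$.
\end{proof}

\subsection{Algebraic surgery}

\begin{thm}\label{t:zero}
The class of $(C,\psi)$ in $L_d^h(\ZZ G)$ is zero.
\end{thm}

\begin{proof}
By Lemma \ref{l:X}(2), the complexes $C$, $D$, $D'$ and $\overline D$ are equivalent to finite free complexes. By Lemma \ref{l:kernel} and Proposition \ref{p:lift}, there is a class in $H_{d+1}(\Pi;\cQ)$ with boundary $\psi$ and transfer $\langle\lambda\rangle$. This is a quadratic structure on the pair $C\to\overline D$. Algebraic surgery on the pair \cite[I, Section 4]{R80} gives a quadratic Poincar\'e complex $C'$ cobordant to $C$, where $\Sigma C'$ is the cone of the duality map
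$$\overline D^{\,d+1-*}\longrightarrow\cone(C\to\overline D).$$
This map depends only on $\langle\lambda\rangle$, and so it is the composite
$$\overline D^{\,d+1-*}\longrightarrow D^{d+1-*}\xrightarrow{\ \lambda\otimes h\ }\cone(C\to D)\longrightarrow\cone(C\to\overline D).$$
The middle map is an equivalence, by (b) and the unimodularity of $\lambda$. The outer maps have cones $(D')^{d+1-*}$ and $\Sigma D'$. Hence there is an exact triangle
$$(D')^{d-*}\longrightarrow C'\longrightarrow D'.$$

In case (C) we have $D'=0$, so $C'$ is contractible. In case (N), $D'$ is equivalent to a finite free complex concentrated in degrees at most
$$\ell+\frac{n-3}2=\frac d2-1.$$
So $(D')^{d-*}$ lies in degrees at least $d/2+1$, and $C'$ is equivalent to a finite free complex which is zero in degree $d/2$. Such a complex is the direct sum $C'_-\oplus C'_+$ of its parts below and above that degree. The groups $H_i(\Pi;C'_+\otimes C'_+)$ vanish for $i\le d+1$, so the quadratic structure extends over the pair $C'\to C'_+$. The duality of $C'$ restricts to an equivalence $(C'_+)^{d-*}\to C'_-$, so this pair is Poincar\'e. Thus $C'$ is null-cobordant.
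\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main1}]
We have $d\ge6$. By Theorem \ref{t:zero} and Wall's theorem \cite{W99}, the normal map of Lemma \ref{l:normal} is normally bordant to a homotopy equivalence from a closed smooth manifold. Let $M'$ be the universal cover of that manifold. Then $G$ acts freely and smoothly on $M'$, and trivially on its homology by Lemma \ref{l:X}(1).

Identify $X$ up to homotopy with a fibre $X_b\cong S^n\times S^m$. By Lemma \ref{l:normal}(2), the homotopy equivalence $M'\to X_b$ is normally bordant to the identity. Since $d$ is even, $L_{d+1}(\ZZ)=0$. The simply connected surgery exact sequence now shows that $M'$ is diffeomorphic to $X_b$. Finally, $n$ is as large as we please by our choice of the $V_p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main2}]
Combine Theorems \ref{t:main1} and \ref{t:jackson}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:main}]
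The group $\Qd(p)$ has even order and non-abelian Sylow $p$-subgroups, which gives (1) and (2). By the list of simple groups of rank two in \cite{AS01}, the groups in (3) are among $\PSL_2(p)$, $\PSL_2(p^2)$, $\PSU_3(p)$ with $9\nmid p+1$, $\PSU_3(4)$, $A_7$ and $M_{11}$. Their Sylow subgroups of odd order are abelian, except for the Sylow $p$-subgroup $S$ of $\PSU_3(p)$. In that case $S$ is extraspecial of order $p^3$ and its normaliser controls fusion. So inducing the reduced regular representation of $Z(S)$ gives an effective representation of $S$. At every other prime Theorem \ref{t:jackson} provides one, and Theorem \ref{t:main1} applies.
\end{proof}

\end{document}
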